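\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CJ}{{\mathcal J}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\sd}{{\mathsf d}}
\newcommand{\sN}{{\mathsf N}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\HF}{\operatorname{HF}}
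\newcommand{\GW}{\operatorname{GW}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[The quantum connection and periodic orbits]{The Quantum Connection and Periodic Orbits in Hamiltonian Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Conley conjecture for every closed, weakly monotone symplectic manifold whose quantum differential equation is regular singular. In particular, the Chance--McDuff conjecture holds for weakly monotone manifolds: if a Hamiltonian diffeomorphism has finitely many periodic points, then the quantum product differs from the cup product.

For an arbitrary closed symplectic manifold of dimension $2n$, we show that the existence of such a diffeomorphism forces every compatible almost complex structure to have a non-constant holomorphic sphere, and forces the minimal Chern number to be at most $n+1$. This bound is sharp and confirms a conjecture of G\"urel. The manifold need not be rational, and the diffeomorphism need not be non-degenerate or a pseudo-rotation.
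\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
This paper concerns the relation between periodic orbits of Hamiltonian systems and holomorphic spheres in the underlying manifold. Let $(M^{2n},\omega)$ be a closed, connected symplectic manifold with first Chern class $c_1$ and minimal Chern number $N$. We say that \emph{the Conley conjecture holds for $M$} if every Hamiltonian diffeomorphism of $M$ with finitely many fixed points has periodic points of arbitrarily large minimal period. In this case every Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.

Irrational rotations of $\CP^n$ show that some condition on $M$ is needed, and two have been proposed; see \cite{GG09,GG15}.
\begin{itemize}
\item Chance and McDuff conjectured that a manifold carrying a Hamiltonian diffeomorphism with finitely many periodic points has a non-trivial Gromov--Witten invariant, or at least a non-constant holomorphic sphere.
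\item G\"urel conjectured that no such diffeomorphism exists when $N$ is large, for instance when $N>2n$.
\end{itemize}
We prove the first conjecture in its Gromov--Witten form for weakly monotone manifolds, and in its geometric form for all manifolds. We prove the second one with the optimal threshold.

\subsection{The Conley conjecture}
Assume that $M$ is weakly monotone, i.e., $M$ is monotone or $N\geq n-2$. This is always so when $\dim M\leq 6$. Let $*$ be the quantum product on rational cohomology, with spheres in a class $A$ weighted by $T^{\omega(A)}q^{c_1(A)}$. Only classes with $c_1(A)\geq 0$ contribute. Hence the quantum connection
$$
\CQ=q\frac{\p}{\p q}+c_1*
$$
acts on classes depending polynomially on $q$. Consider the condition
\begin{equation}
\label{eq:R}
\sup_{j\geq 0}\,\deg_q \CQ^j(1)<\infty. \tag{R}
\end{equation}
It says that the differential equation generated by the unit has a regular singularity at $q=\infty$.

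\begin{Theorem}
\label{thm:main}
The Conley conjecture holds for every closed, weakly monotone symplectic manifold satisfying \eqref{eq:R}.
\end{Theorem}

\begin{Corollary}[The Chance--McDuff conjecture]
\label{cor:CM}
Assume that $M$ is weakly monotone and that the Conley conjecture fails for $M$. Then
$$
\GW_{A,3}\big(c_1,c_1^j,a\big)\neq 0
$$
for some $j\leq n$, some $a\in H^*(M;\Q)$ and some class $A$ with $c_1(A)>0$. If, in addition, $[\omega]$ is a positive multiple of $c_1$, then $c_1$ is not nilpotent in quantum cohomology.
\end{Corollary}

The next two results need no monotonicity assumption.

\begin{Theorem}
\label{thm:no-spheres}
The Conley conjecture holds for every closed symplectic manifold admitting a compatible almost complex structure without non-constant holomorphic spheres.
\end{Theorem}

\begin{Corollary}
\label{cor:N}
The Conley conjecture holds for every closed symplectic manifold with $n+2\leq N\leq\infty$. If it fails for a manifold with $N=n+1$, then $H^*(M;\Q)=\Q[c_1]/(c_1^{n+1})$.
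\end{Corollary}

The threshold cannot be lowered, because $N=n+1$ for $\CP^n$.

Let us compare these statements with earlier work. The Conley conjecture for symplectically aspherical manifolds was established in \cite{SZ,Hi,Gi}. Ginzburg and G\"urel \cite{GG09} proved it for rational manifolds with $N=\infty$, and Hein \cite{He} removed the rationality assumption. For rational manifolds with finite $N>3n/2$, the paper \cite{GG09} gives $\lceil N/n\rceil$ periodic orbits; Corollary \ref{cor:N} gives infinitely many once $n\geq 2$. Negative monotone manifolds were treated in \cite{ChGG,GG12}. The most general previous result known to us is that of \cite{GG19}: if some Hamiltonian diffeomorphism has finitely many periodic orbits, then $\omega(A)>0$ and $c_1(A)>0$ for some $A\in\pi_2(M)$. This is a topological conclusion, and it holds automatically when $\omega$ and $c_1$ are linearly independent on $\pi_2(M)$.

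Holomorphic spheres were previously obtained for pseudo-rotations, whose periodic points are not just finite in number but homologically as few as possible; see \cite{CGG20,CGG22a,Sh20}. In that setting Bai, Shelukhin, Wilkins and Xu \cite{BSWX} proved geometric uniruledness for all closed manifolds, and they also cover maps that are minimal for rational Floer homology. Our conclusions are different from uniruledness, but they require no minimality.

\begin{Example}
Condition \eqref{eq:R} holds when there are no holomorphic spheres of positive Chern number. Thus the Conley conjecture holds for the following manifolds.
\begin{itemize}
\item Minimal symplectic four-manifolds that are neither rational nor ruled. Indeed, a simple holomorphic sphere with $c_1>0$ could be smoothed to a connected embedded symplectic surface with $c_1>0$, and these manifolds contain no such surface; see \cite{MS96}.
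\item Smooth projective threefolds with nef canonical bundle, equipped with any K\"ahler form.
\item Closed K\"ahler manifolds of any dimension without rational curves, by Theorem \ref{thm:no-spheres}.
\end{itemize}
Already the elliptic surfaces $E(m)$, $m\geq 3$, are not covered by \cite{GG19} for any symplectic form, since they are simply connected with $c_1\neq 0$ and $c_1^2=0$.
\end{Example}

\begin{Remark}
One expects a manifold for which the Conley conjecture fails to be uniruled. We do not prove this. For instance, blow-ups of $T^4$ violate \eqref{eq:R} and are not covered. Nor do we prove Corollary \ref{cor:CM} beyond the weakly monotone case, which would require carrying out Section \ref{sec:moduli} in a framework such as \cite{BX}.
\end{Remark}

\subsection{The method}
Suppose that the iterations of a Hamiltonian $H$ create no new orbits, and fix a large prime $p$. For suitable large $k$, the Floer differential of the $k$th iteration vanishes up to an energy proportional to $k$. In this energy range, the $\Z/p$-equivariant Floer homology of the $pk$th iteration is a free module of bounded rank. We equip it with a connection whose exponents at one singular point are the Conley--Zehnder indices modulo $p$. The equivariant pair-of-pants product transfers \eqref{eq:R} to this connection, making its other singular point regular. The unit provides an exponent there. Comparing the exponents at the two points yields a symplectically degenerate maximum, and such an orbit is incompatible with the vanishing of the differential.

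Several ingredients are borrowed. The equivariant product and its localization property are due to Seidel \cite{Se15} and Shelukhin--Zhao \cite{ShZ}. Growth of bars under iteration was discovered by Shelukhin \cite{Sh22}, and the shortest bar is used in \cite{CGG22b}. Our connection and its compatibility with the product are modeled on Seidel \cite{Se18} and Seidel--Wilkins \cite{SW}. Deducing regularity from nilpotent $p$-curvature goes back to Katz \cite{Ka}; see \cite{Ch,PS} for mod $p$ methods applied to the quantum connection. The comparison of exponents on truncated Floer homology, and its use in dynamics, appear to be new.

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes notation and collects standard facts. In Section \ref{sec:proofs} we derive the results above from two Floer-theoretic statements, Theorem \ref{thm:eq} and Proposition \ref{prop:sdm}. These are proved in Sections \ref{sec:eq} and \ref{sec:sdm}.

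\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions and basic definitions}
Throughout, either $M$ is weakly monotone and $J_0$ is a generic compatible almost complex structure, or $J_0$ is a compatible almost complex structure without non-constant spheres. In both cases all simple $J_0$-spheres are regular and none has negative Chern number. Thus Floer homology, the PSS isomorphism and the pair-of-pants product are defined over any field by the classical methods of \cite{HS,PSS,MS}. In the second case $*$ is the cup product and \eqref{eq:R} holds. All almost complex structures below lie in a fixed small $C^0$-neighborhood of $J_0$.

Our sign conventions for the action and the Conley--Zehnder index $\mu$ are those of \cite{GG09}. The Floer differential decreases both, and a small non-degenerate maximum has $\mu=n$. Hamiltonians are one-periodic, $H^{(k)}_t=kH_{kt}$ is the $k$th iteration, and $\|H\|$ is the Hofer norm. Unless stated otherwise, an \emph{orbit} is a contractible one-periodic orbit.

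Let $p$ be an odd prime and $\F=\F_p$. Let $R$ be the valuation ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in\F$ and $0\leq\lambda_i\to\infty$. Denote its valuation by $\nu$, its maximal ideal by $\fm$ and its fraction field by $\Lambda$. For $0<b<\infty$, set
$$
R_b=R/T^bR,\qquad \CR=R[q^{\pm1}],\qquad \CR_b=R_b[q^{\pm1}],\qquad \p=q\frac{\p}{\p q}.
$$
The variable $q$, and a second variable $u$ used later, have degree two. Completions are taken degree by degree. Thus $\CR_b[[u]]=R_b[[z]][q^{\pm1}]$, where $z=u/q$. \emph{Reduction} means reduction of all coefficients modulo $\fm$.

The Hamiltonians of interest will be iterations of a single Hamiltonian $H$, and their orbits will be iterations of the finitely many orbits of $H$. Fix a section of $\det_\C TM$ that is transverse to zero and whose zero set $D$ misses these orbits. The section determines a homotopy class of trivializations of $TM$ along every loop in $M\setminus D$. We use it to define $\mu$, the mean index $\Delta$ and the degree $|y|=n-\mu(y)$. Then $\Delta(x^k)=k\Delta(x)$, and a Floer cylinder $v$ from $y$ to $y'$ has index $|y'|-|y|+2\,v\cdot D$.

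\subsection{Floer homology and local Floer homology}
\label{sec:floer}
Let $K$ have finitely many orbits, and let $F$ be a small generic perturbation of $K$. Each orbit of $F$ is close to a unique orbit of $K$. For a Floer curve $v$, let $\CE(v)$ be the total action of its inputs minus the action of its output. Here the actions are evaluated at the nearby orbits of the \emph{unperturbed} Hamiltonians, with cappings matched along $v$. For continuation along a homotopy $K^s$, we add the usual bound $\iint\max_M\p_sK^s$ to $\CE(v)$. We call $v$ \emph{local} if it is uniformly close to a zero-energy solution of the unperturbed equation. Local curves miss $D$.

The following fact is standard; cf.\ \cite{ShZ,Sh22}.

\begin{Lemma}
\label{lem:gap}
Consider the equation for the differential, a pair-of-pants product or a continuation map, where the Hamiltonians at the ends have finitely many orbits. There is $\eps>0$ such that, for all sufficiently small perturbations of the Hamiltonian term and all domain-dependent almost complex structures, every solution $v$ either has $\CE(v)\geq\eps$ or is local with $\CE(v)=0$.
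\end{Lemma}

\begin{proof}
Take solutions $v_i$ with perturbations tending to zero and $\limsup\CE(v_i)\leq 0$. Their geometric energies tend to zero. The isoperimetric inequality, applied to the graphs of $v_i$, gives uniform local H\"older bounds; this uses only $C^0$-control of the almost complex structures. Hence, after any translations along the ends, a subsequence converges locally uniformly to a zero-energy solution. There are finitely many such solutions and their graphs are disjoint. Since the domain is connected, $v_i$ is local for large $i$. On local curves $\CE$ takes finitely many values, all non-negative.
\end{proof}

We always count a curve $v$ with the weight $T^{\CE(v)}q^{v\cdot D}$. This gives a free graded complex $C(K)$ over $\CR$, generated by the orbits of $F$. It is independent of $F$ up to homotopy equivalence, and products and continuation maps are defined over $\CR$. Set
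$$
\HF(K;b)=H\big(C(K)\otimes R_b\big).
$$
The reduction of $C(K)$ is the direct sum of the local Floer complexes, with $q$ adjoined. Let $\HF(K,x)$ be the local Floer homology of an orbit $x$ over $\F$, and put $r(K)=\sum_x\dim\HF(K,x)$. We need two properties; see \cite{SZ,GG10,GG09}.
\begin{itemize}
\item[(LF1)] The generators of the local complex of $x$ have degrees in the interval $[-\Delta(x),\,-\Delta(x)+2n]$.
\item[(LF2)] If no eigenvalue $\lambda\neq 1$ of the linearized return map of $x$ satisfies $\lambda^k=1$, then $\dim\HF(K^{(k)},x^k)=\dim\HF(K,x)$.
\end{itemize}

\subsection{The shortest bar and the action selector}
\label{sec:bars}
By the homological perturbation lemma, $C(K)$ deformation retracts onto a free complex $C_{\min}(K)$ of rank $r(K)$ whose differential reduces to zero. Since $R$ is a valuation ring, $C_{\min}(K)$ is a direct sum of $\dim H^*(M;\F)$ complexes of rank one and of two-term complexes
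$$
\CR\xrightarrow{\;T^{\beta_i}\;}\CR,\qquad \beta_i>0.
$$
Set $\beta(K)=\min\beta_i$, with $\beta(K)=\infty$ if there are no such summands. For $b\leq\beta(K)$ we have $\HF(K;b)=C_{\min}(K)\otimes R_b$.

The numbers $\beta_i$ are the limits, as $F\to K$, of the lengths of the longest finite bars of $F$. By \cite{UZ}, the $i$th largest length is Lipschitz in the Hofer metric. The number of the $\beta_i$ is determined by $r(K)$. Hence $\beta$ is Hofer--Lipschitz among Hamiltonians with the same $r$. In particular,
\begin{equation}
\label{eq:stab}
\beta\big(H^{(k+l)}\big)\geq\beta\big(H^{(k)}\big)-2l\|H\|
\quad\text{if}\quad r\big(H^{(k+l)}\big)=r\big(H^{(k)}\big).
\end{equation}

Let $1\in H(C(K)\otimes\Lambda)$ be the PSS image of the unit. Let $c(K)$ be the least $c$ for which $T^c\cdot 1$ is represented by a cocycle of $C(K)$. This is the usual action selector of the fundamental class \cite{Oh}. The sequence $c(H^{(k)})$ is subadditive and bounded below by $-k\max|H|$. Therefore $c(H^{(k)})/k$ converges, and for fixed $p$,
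\begin{equation}
\label{eq:defect}
\delta_k:=p\,c\big(H^{(k)}\big)-c\big(H^{(pk)}\big)=o(k).
\end{equation}

\subsection{Cohomology of the cyclic group}
\label{sec:group}
Let $G=\Z/p$, with generator $g$, and put $\sN=\sum_{i=0}^{p-1}g^i$. For a complex $(X,d)$ with a $G$-action, let $X_G=X[[u]]\oplus X[[u]]$, where degrees in the second summand are raised by one, with differential
$$
\sd(x,y)=\big(dx+u\sN y,\ (g-1)x-dy\big).
$$
The \emph{Tate cohomology} of $X$ is $H(X_G)[u^{-1}]$. It is invariant under equivariant quasi-isomorphisms. It vanishes when $G$ freely permutes a collection of subcomplexes whose direct sum is $X$. On a $p$th tensor power, $G$ acts by cyclic permutations with Koszul signs. As $p$ is odd, $a^{\otimes p}$ is invariant for every homogeneous $a$. Commutators of operators are graded.

\section{The Conley conjecture type results}
\label{sec:proofs}

\subsection{The input from Floer theory}
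Call $K$ \emph{$p$-perfect} if it has finitely many orbits and, for every power $k$ of $p$, all orbits of $K^{(k)}$ are iterations of these and $r(K^{(k)})=r(K)$. Powers of Floer classes are taken with respect to the pair-of-pants product.

\begin{Theorem}
\label{thm:eq}
Let $K$ be $p$-perfect.
\begin{itemize}
\item[(E1)] We have $\beta(K^{(p)})\geq p\beta(K)$.
\item[(E2)] If $0\neq e\in\HF(K,x)$ has degree $-\Delta(x)$, then $e^p\neq 0$ in $\HF(K^{(p)},x^p)$.
\end{itemize}
Moreover, for every finite $b\in(0,\beta(K)]$ there are a free graded $\CR_b[[u]]$-module $\CH$ of rank $2r(K)$ and an additive operator $\nabla$ on $\CH$ of degree two, satisfying
$$
\nabla(\phi\xi)=\phi\nabla\xi+u(\p\phi)\xi\quad\text{for }\phi\in\CR_b[[u]],
$$
with the following properties.
\begin{itemize}
\item[(E3)] There is a homogeneous basis $\xi_i$ of $\CH$ such that every $\nabla\xi_i$ reduces to zero. For each $i$, some group $\HF(K^{(p)},x^p)$ is non-zero in degree $|\xi_i|$ or $|\xi_i|-1$.
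\item[(E4)] Every homogeneous cocycle $a\in C(K)\otimes R_b$ determines linear maps
$$
\St_a^0,\ \St_a^1\colon H^*(M;\F)\otimes\CR_b[[u]]\to\CH
$$
of degrees $p|a|$ and $p|a|+1$, which intertwine $u\p+c_1*$ with $\nabla$. As $a$ varies, the elements $\St_a^0(1)$ and $\St_a^1(1)$ span $\CH[u^{-1}]$.
\item[(E5)] There is an $\CR_b$-linear map $\CH/u\CH\to\HF(K^{(p)};b)$ sending $\St_a^0(1)$ to $[a]^p$ for every $a$.
\end{itemize}
\end{Theorem}

The second statement excludes symplectically degenerate maxima.

\begin{Proposition}
\label{prop:sdm}
Let $K$ be $p$-perfect and let $x$ be an orbit of $K$ with $\Delta(x)\in 2\Z$. Then $\HF(K,x)$ vanishes in degree $-\Delta(x)$.
\end{Proposition}

\subsection{Comparison of exponents}
The essential feature of the next lemma is that the range of $j$ is one-sided and independent of $p$.

\begin{Lemma}
\label{lem:exp}
Let $O$ be a valuation ring of characteristic $p$ with residue field $\F$. Set $L=O[[z]]^m$ and
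$$
\theta=z\frac{d}{dz}+z^{-1}\Gamma(z),
$$
where the matrix $\Gamma$ has entries in $O[[z]]$ and reduces to $z\operatorname{diag}(\nu_1,\ldots,\nu_m)$ with $\nu_i\in\F$. Assume that $\theta^p-\theta$ is nilpotent on $L[z^{-1}]$. Let $s\in L$ and $f\in\F[t]$ satisfy $s(0)\neq 0$ and $f(\theta)s=0$. Then $f(\nu_i+j)=0$ for some $i$ and some integer $0\leq j<m$.
\end{Lemma}

\begin{proof}
Let $\Bbbk$ be the fraction field of $O$ and $L_\Bbbk=\Bbbk[[z]]^m$. The operator $\theta^p-\theta$ is linear over Laurent series, so it is also nilpotent on $\Bbbk((z))^m$. Thus $\theta$ is annihilated by a monic polynomial over $\F$.

We first show, following the classical arguments of \cite{Ka,GL}, that
\begin{equation}
\label{eq:GL}
\theta^jL_\Bbbk\subset z^{1-m}L_\Bbbk\quad\text{for all } j\geq 0.
\end{equation}
Take $0\neq e\in L_\Bbbk$, and let $\theta^de=\sum_{i<d}a_i\theta^ie$ be the first linear relation over $\Bbbk((z))$ among the vectors $\theta^ie$. Then $d\leq m$. Suppose that some $a_i$ has a pole, so that
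$$
\rho:=\max_i\frac{-\ord a_i}{d-i}>0.
$$
On the span of these vectors, use the norm $\|\sum_{i<d} f_i\theta^ie\|=\max_i 2^{i\rho-\ord f_i}$. In this basis $\theta=z\,d/dz+\Gamma_0$, where $\Gamma_0$ is the companion matrix of the relation. We have $\|z\,d/dz\|\leq 1$ and $\|\Gamma_0\|\leq 2^\rho$. By the Newton polygon, $\Gamma_0$ has an eigenvalue of order $-\rho$, and so $\|\Gamma_0^j\|=2^{j\rho}$. The ultrametric inequality now gives $\|\theta^j\|=2^{j\rho}$ for all $j$. This contradicts the polynomial relation for $\theta$.

Hence all $a_i$ lie in $\Bbbk[[z]]$, and the $\Bbbk[[z]]$-span of $e,\ldots,\theta^{d-1}e$ is $\theta$-invariant. This span is contained in $z^{1-m}L_\Bbbk$, which proves \eqref{eq:GL}.

Let $L'$ be $z^m$ times the $\Bbbk[[z]]$-span of all $\theta^jL_\Bbbk$. Then $L'$ is $\theta$-invariant and
$$
z^mL_\Bbbk\subset L'\subset zL_\Bbbk.
$$
The module $L''=L'\cap L=L'\cap L[z^{-1}]$ is $\theta$-invariant too. The quotient $Y=L/L''$ is finitely generated and torsion-free over $O$, hence free. Since $s(0)\neq0$, the class of $s$ in $Y$ is non-zero. Write it as $\lambda[s']$, where $0\neq\lambda\in O$, $s'\in L$, and $[s']$ has non-zero image in $Y\otimes_O\F$. From $\lambda s'-s\in L'$ we get $f(\theta)s'\in L'$, and therefore $f(\theta)s'\in L''$.

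Now pass to the residue field. The reduced operator $\bar\theta$ preserves $\F[[z]]^m$ and the image of $L''$ in it. The quotient of the former by the latter is $Y\otimes_O\F$. It is a quotient of $(\F[z]/z^m)^m$, so the eigenvalues of $\bar\theta$ on it are among the numbers $\nu_i+j$ with $0\leq j<m$. It also contains a non-zero vector killed by $f(\bar\theta)$, namely the image of $s'$. The lemma follows.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:no-spheres}}
In both cases \eqref{eq:R} holds. Denote the supremum in it by $\ell$. Suppose that the time-one map $\varphi$ of $H$ has finitely many fixed points and that the minimal periods of its periodic points are bounded.

\subsubsection*{Step 1: the choice of $p$}
Let $Q$ be a common multiple of the following finitely many numbers: the minimal periods; the orders of the roots of unity occurring as eigenvalues of $d\varphi$ at fixed points; and the finite orders in $\pi_1(M)$ of the loops traced by the fixed points. If $k$ is prime to $Q$, then the orbits of $H^{(k)}$ are exactly the iterations of the orbits of $H$, and $r(H^{(k)})=r(H)$ by (LF2). Hence $H^{(k)}$ is $p$-perfect whenever $pk$ is prime to $Q$.

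Let $l_0$ be the number of orbits of $H$, and let $r_0$ be the number of orbits of a fixed small non-degenerate perturbation. Then $r(H)\leq r_0$ for every $p$. Choose $0<\eta<1/2$ so that, for every orbit $x$ of $H$:
\begin{itemize}
\item if $\Delta(x)/2$ is rational with denominator $d$, then $\eta<1/d$;
\item if $\Delta(x)/2$ is irrational, then $\dist(Ql\Delta(x)/2,\Z)>2\eta$ for $1\leq l\leq l_0$.
\end{itemize}
Fix an odd prime $p$, dividing neither $Q$ nor the order of the torsion in $H^*(M;\Z)$, such that
\begin{equation}
\label{eq:p}
p\eta>n+\ell+2r_0.
\end{equation}

\subsubsection*{Step 2: the choice of iterations}
Consider the $l_0+1$ integers $k=p^j+Ql$ with $0\leq l\leq l_0$. An orbit with irrational mean index satisfies $\dist(k\Delta(x)/2,\Z)\leq\eta$ for at most one of them. So for every $j$ we can pick one such $k$ with
\begin{equation}
\label{eq:k}
k\Delta(x)/2\in\Z\quad\text{or}\quad\dist\big(k\Delta(x)/2,\Z\big)>\eta\qquad\text{for every orbit }x.
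\end{equation}
From now on, $k$ runs through this sequence. Fix $0<b_0<\beta(H)$. By (E1) and \eqref{eq:stab}, for large $k$,
$$
\beta\big(H^{(k)}\big)\geq p^j\beta(H)-2Ql_0\|H\|\geq b_0k.
$$
We apply Theorem \ref{thm:eq} with $K=H^{(k)}$ and $b=b_0k$.

\subsubsection*{Step 3: the $p$-curvature}
By the divisor axiom, non-zero classes with $c_1(A)=0$ do not contribute to $c_1*$. Hence $\CQ$ preserves the $q$-adic filtration and acts on its $j$th graded piece as $j+c_1\cup$. It follows that $\prod_{j=0}^\ell(\CQ-j)^{n+1}(1)$ is divisible by $q^{\ell+1}$. Its $q$-degree is at most $\ell$, so it vanishes. Gromov--Witten invariants are integers in our setting, and we may homogenize this identity and reduce it modulo $p$:
\begin{equation}
\label{eq:ode}
\prod_{j=0}^\ell\big((u\p+c_1*)-ju\big)^{n+1}(1)=0.
\end{equation}
Set $\theta=-u^{-1}\nabla$ and $f(t)=\prod_{j=0}^\ell(t+j)^{n+1}$. By (E4), $f(\theta)$ kills all the elements $\St_a^0(1)$ and $\St_a^1(1)$. Since $\ell<p$, the polynomial $f$ divides $(t^p-t)^{n+1}$. The operator $\theta^p-\theta$ is linear because $\p^p=\p$, and these elements span $\CH[u^{-1}]$. Therefore
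\begin{equation}
\label{eq:nilp}
(\theta^p-\theta)^{n+1}=0\quad\text{on }\CH[u^{-1}].
\end{equation}

Let $L_k$ be the degree-zero part of $\CH$. It is free over $R_b[[z]]$ of some rank $m\leq 2r_0$, with basis $q^{-|\xi_i|/2}\xi_i$, where $\xi_i$ runs through the basis elements of even degree. Note that $\p z=-z$ and that $z\theta=-q^{-1}\nabla$ preserves $L_k$. Thus $\theta=z\,d/dz+z^{-1}\Gamma_k(z)$ in this basis. By (E3), $\Gamma_k$ reduces to $z\operatorname{diag}(\nu_i)$, where $\nu_i=|\xi_i|/2 \bmod p$. After passing to a subsequence, $m$ and the $\nu_i$ are independent of $k$.

\subsubsection*{Step 4: the unit}
Let $a\in C(K)$ be a degree-zero cocycle representing $T^{c(K)}\cdot1$, and set $s_k=\St_a^0(1)\in L_k$. Then $f(\theta)s_k=0$. We claim that, for large $k$, some coordinate of $s_k(0)$ has valuation at most the number $\delta_k$ from \eqref{eq:defect}.

The power $a^p$ is represented by a cocycle $a'\in C_{\min}(K^{(p)})$ whose class over $\Lambda$ is $T^{pc(K)}\cdot 1$. By (E1), $\HF(K^{(p)};b)=C_{\min}(K^{(p)})\otimes R_b$. Suppose that $s_k(0)$ is divisible by $T^\lambda$ with $\lambda\leq b$. Then so is $a'$, by (E5). Hence $T^{-\lambda}a'$ is a cocycle of $C_{\min}(K^{(p)})$, which gives $c(K^{(p)})\leq pc(K)-\lambda$, that is, $\lambda\leq\delta_k$. Since $\delta_k<b$ for large $k$, the claim follows.

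\subsubsection*{Step 5: passing to the limit}
Fix a non-principal ultrafilter $\mathcal U$ on our sequence of iterations, and set
$$
O=\Big(\prod_kR\Big)\Big/\Big\{(a_k)\ \Big|\ \lim_{\mathcal U}\nu(a_k)/k>0\Big\}.
$$
This is a domain in which, of any two elements, one divides the other. So $O$ is a valuation ring. Its residue field is $\F$, the residue of $(a_k)$ being the $\mathcal U$-limit of the residues of the $a_k$. The element $(T^{b_0k})$ vanishes in $O$, and hence $\prod_kR_{b_0k}$ maps to $O$.

Apply this map to the coefficients of $\Gamma_k$ and $s_k$. We obtain $\Gamma$ and $s$ over $O[[z]]$. The identities \eqref{eq:nilp} and $f(\theta)s=0$ persist, since they amount to polynomial identities in the coefficients. By Step 4 and \eqref{eq:defect}, $s(0)\neq0$. Lemma \ref{lem:exp} now yields an index $i$ and an integer $0\leq j<\ell+2r_0$ with $\nu_i+j=0$ in $\F$.

\subsubsection*{Step 6: the index count}
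Fix any $k$ in the sequence, and write $|\xi_i|/2+j=-pw$ with $w\in\Z$. By (E3), there are an orbit $x$ of $H$ and $\iota\in\{0,1\}$ such that $\HF(H^{(pk)},x^{pk})$ is non-zero in degree $|\xi_i|-\iota$. By (LF1), this degree equals $-pk\Delta(x)+\lambda$ with $0\leq\lambda\leq 2n$. Thus
$$
2p\big(k\Delta(x)/2-w\big)=\lambda+\iota+2j.
$$
By \eqref{eq:p}, the right-hand side lies in $[0,2p\eta)$. Hence \eqref{eq:k} forces $k\Delta(x)/2=w$, and then $\lambda=0$. So $\Delta(x^{pk})$ is even and $\HF(H^{(pk)},x^{pk})$ is non-zero in degree $-\Delta(x^{pk})$. This contradicts Proposition \ref{prop:sdm} for $H^{(pk)}$. \qed

\subsection{Proof of Corollaries \ref{cor:CM} and \ref{cor:N}}
Suppose that $c_1*c_1^j=c_1^{j+1}$ for all $j\leq n$. Then $\CQ^j(1)=c_1^j$ for all $j$, and \eqref{eq:R} holds. Only classes with $c_1(A)>0$ can deform these products, and the first assertion of Corollary \ref{cor:CM} follows.

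When $[\omega]$ is a positive multiple of $c_1$, we may absorb $T$ into $q$. Chen \cite{Ch} proved that the quantum connection then has unramified exponential type at $q=\infty$: formally, it is a direct sum of regular singular connections twisted by exponential factors given by the eigenvalues of $c_1*$. If $c_1$ is nilpotent, the singularity is therefore regular. Then $1$ lies in a $\CQ$-invariant lattice over $\C[[q^{-1}]]$, which implies \eqref{eq:R}. This proves the second assertion.

A manifold with $N\geq n+1$ is weakly monotone. The class $c_1*c_1^j$ has degree $2j+2$, and its quantum corrections are divisible by $q^N$. Thus it is undeformed when $j+1<N$, which settles the case $N\geq n+2$.

Suppose that $N=n+1$ and the Conley conjecture fails. Then $c_1*c_1^n$ is a non-zero multiple of $q^N$. So $c_1^n\neq 0$, and $c_1$ is invertible in quantum cohomology over the rational Novikov field with $q^{\pm N}$ adjoined. For $0\leq j\leq 2n+1$, the part of degree $j$ of this ring has dimension $b_j(M)$. Hence $b_0=b_2=\ldots=b_{2n}$ and $b_1=b_3=\ldots=b_{2n+1}=0$. \qed

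\section{The connection in equivariant Floer homology}
\label{sec:eq}

In this section we prove Theorem \ref{thm:eq}. Fix a $p$-perfect $K$ and a finite $b>0$. Put $r=r(K)$ and $C=C(K)\otimes R_b$. We choose the perturbation $F$ so that $F^{(p)}$ is also non-degenerate.

\subsection{The moduli spaces}
\label{sec:moduli}
Only curves with $\CE<b$ are counted. By Gromov compactness, $J_0$ has a contractible neighborhood $\CJ$ in which no almost complex structure has a sphere of negative Chern number and area at most $b+1$; cf.\ \cite{On,MS}. All almost complex structures below take values in $\CJ$. Consequently, replacing a multiply covered bubble by the underlying simple sphere never raises the index, and for generic data sphere bubbling has codimension at least two in families of any dimension.

The data are chosen inductively over the skeleta of $S^\infty$. Since $G$ acts freely on $S^\infty$, equivariance does not obstruct transversality. We use only moduli spaces of dimension zero and one, with the usual gluing and orientations; see \cite{MS,PSS,ShZ,SW}.

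\subsubsection{The complex $X$}
Take the $G$-invariant Morse--Smale pair on $S^\infty$ from \cite{ShZ}, which has $p$ critical points of each index. Choose a generic family $J_{w,t}\in\CJ$, $(w,t)\in S^\infty\times S^1$, invariant under the diagonal action of $G$ and independent of $w$ near each critical point.

Let $X$ be the product of copies of $\CR_b$ indexed by the pairs $(w,y)$, where $w$ is a critical point and $y$ is an orbit of $F^{(p)}$. Such a pair has degree $\operatorname{ind}(w)+|y|$. The differential counts, modulo translation, pairs consisting of an ascending gradient line $w(s)$ and a solution of
$$
\p_sv+J_{w(s),t}\big(\p_tv-X_{F^{(p)}}\big)=0.
$$
This is the Floer complex of a family \cite{Hu}. The group $G$ acts on $X$ by signed permutations of the generators, commuting with $d$ and with the coefficientwise operator $\p$.

Let $\bar X$ be the complex over $\F$ obtained by counting only local curves. It has finite dimension in each degree, and by Lemma \ref{lem:gap} its differential agrees with that of $X$ modulo $T^\eps$. Since $S^\infty$ is contractible, the spectral sequence of the family shows that restriction to the fiber over a minimum induces an isomorphism
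\begin{equation}
\label{eq:Xbar}
H(\bar X)\cong\bigoplus_x\HF\big(K^{(p)},x^p\big).
\end{equation}
By the perturbation lemma, $X$ retracts onto a free complex of rank $r$. Restriction induces a map from this complex to $C_{\min}(K^{(p)})\otimes R_b$ whose reduction is invertible. Thus
\begin{equation}
\label{eq:X}
X\simeq C_{\min}\big(K^{(p)}\big)\otimes R_b.
\end{equation}

\subsubsection{A marked point on the cylinder}
Let $V\colon X\to X$ count trajectories of index two together with a point of the line $\R\times\{0\}$ that is mapped to $D$. Let $Z$ be the strip of width $1/p$ between this line and its image under $g$. Let $E\colon X\to X$ count trajectories of index one, multiplied by the intersection number $v|_Z\cdot D$. These operators have degrees two and one, respectively. Both reduce to zero, because local curves miss $D$. Setting $V_i=g^iVg^{-i}$ and $E_i=g^iEg^{-i}$, we have
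\begin{equation}
\label{eq:VE}
[d,V]=0,\qquad [d,E]=V_1-V_0,\qquad [\p,d]=\sum_{i=0}^{p-1}E_i.
\end{equation}
The first identity comes from the breaking of trajectories. For the second, follow $v|_Z\cdot D$ along a one-dimensional moduli space. It is additive at the broken ends, and it jumps exactly when an intersection point crosses one of the two boundary lines of $Z$. The third identity holds because $[\p,d]$ counts trajectories multiplied by $v\cdot D$, and the translates of $Z$ tile the cylinder.

The signs here and below are those of the boundary orientation. We take for $g$ the rotation by $1/p$ or by $-1/p$, whichever makes them as displayed. (The other convention would replace $V$ by $-V$ and $c_1*$ by $-c_1*$. This would not affect \eqref{eq:ode}, as one sees by changing the sign of $u$.)

\subsubsection{The equivariant product}
Let $S=\{\zeta\in\C\mid\zeta^p\neq-1\}$, with $G$ acting by rotations. Pull back Floer's equation for $F$ by the branched covering
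$$
S\to\C^*\cong\R\times S^1,\qquad \zeta\mapsto\zeta^p+1.
$$
The $p$ finite punctures are inputs with Hamiltonian $F$, and infinity is an output with Hamiltonian $F^{(p)}$.

Couple this equation, equivariantly, to an ascending half-line $w\colon[0,\infty)\to S^\infty$. The almost complex structure is $J_0$ near the inputs and near the origin, and $J_{w(s),t}$ near the output. We also add a generic Hamiltonian perturbation, depending on $w(0)$ and supported in a fixed compact set. It is chosen after $F$, uniformly so small that Lemma \ref{lem:gap} applies to $F$ as well as to $K$.

Let $CM$ be a Morse cochain complex of $M$ over $\F$. Counting solutions with a Morse-theoretic constraint at $\zeta=0$ gives an equivariant chain map
$$
P\colon C^{\otimes p}\otimes CM\to X.
$$
The unit $1\in CM$ imposes no constraint. Under \eqref{eq:X}, the map $P(\,\cdot\,;1)$ becomes the usual $p$-fold product.

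The local part of $P(\,\cdot\,;1)$ induces an isomorphism in Tate cohomology. This is the localization theorem of \cite{Se15,ShZ}, and we recall the reason. Filter the local complexes by the action of $F$. Tensors of orbits that are not all equal, and orbits of $F^{(p)}$ that are not iterated, are permuted freely and contribute nothing. What remains is the coefficient of $y^p$ in the image of $y^{\otimes p}$, an element of $H^*(G;\F)$. It is the Euler class of the cokernel of the linearized operator at the trivial solution. This representation has no invariant vectors, so its Euler class is a non-zero multiple of a power of $u$.

\subsubsection{A marked point on $S$}
Add a marked point $\zeta\in S$, required to map to $D$. When $\zeta=0$, the domain is $S$ with a sphere attached at the origin, and this sphere carries both constraints. For $\zeta$ near the origin we let the data depend on $\zeta$, equivariantly, as in \cite{SW}. At $\zeta=0$ they consist of the original data on $S$ and a fixed generic domain-dependent almost complex structure on the sphere. This is consistent with equivariance, since $G$ acts trivially on the three-pointed sphere.

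Let $\gamma=[0,\infty)\subset S$, and let $\Sigma$ be the sector of angle $2\pi/p$ between $\gamma$ and $g\gamma$. It contains one input, which we list first. Let $P_\gamma$ and $P_\Sigma$ count solutions with $\zeta\in\gamma$ and $\zeta\in\Sigma$, respectively. Then
\begin{align}
[d,P_\gamma]&=VP-P\circ\big(\id\otimes\, (c_1*)\big), \label{eq:P1}\\
[d,P_\Sigma]&=gP_\gamma g^{-1}-P_\gamma-EP+P\circ\big([\p,d]\otimes\id\big), \label{eq:P2}\\
\sum_{i=0}^{p-1} g^iP_\Sigma g^{-i}&=[\p,P]+[d,W], \label{eq:P3}
\end{align}
where $W$ is equivariant and, in \eqref{eq:P2}, $[\p,d]$ acts on the first tensor factor. Let us verify these identities. In each of them, breaking that leaves the marked point on the main component accounts for the commutator with $d$.

In \eqref{eq:P1} there are two more kinds of ends. When $\zeta\to\infty$, the marked point leaves on a cylinder, along the line $t=0$, and we get $VP$. When $\zeta\to0$, we get the count for the nodal domain. Inserting a gradient segment of growing length at the node gives an equivariant homotopy from this count to $P\circ(\id\otimes\,(c_1*))$. We include this homotopy in $P_\gamma$, which does not change $gP_\gamma g^{-1}-P_\gamma$.

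In \eqref{eq:P2}, the four terms correspond to the marked point reaching $g\gamma$, reaching $\gamma$, leaving through the output within the strip $Z$, and leaving through the first input. In the last case it ranges over a whole cylinder, which is thus counted with the factor $v\cdot D$.

In \eqref{eq:P3}, the marked point ranges over all of $S$. Deform the data equivariantly to the original ones, which do not depend on $\zeta$, and let $W$ be the parametrized count. Configurations with $\zeta=0$ now have codimension at least two. This remains true for multiply covered spheres, as their Chern numbers are non-negative. For the original data, each rigid solution is counted $v\cdot D$ times, which gives $[\p,P]$.

Now let $a\in C$ and $\xi\in CM$ be homogeneous cocycles. Define invariant cocycles $s=P(a^{\otimes p};\xi)$ and $s'=P(a^{\otimes p};c_1*\xi)$, and cochains
$$
\rho=P_\gamma(a^{\otimes p};\xi),\qquad \kappa=W(a^{\otimes p};\xi),
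$$
$$
\tau=P_\Sigma(a^{\otimes p};\xi)+P\big(\p a\otimes a^{\otimes(p-1)};\xi\big).
$$
Since $[\p,d]a=-d\p a$ and $\sN(\p a\otimes a^{\otimes(p-1)})=\p(a^{\otimes p})$, the three identities give
\begin{equation}
\label{eq:disk}
d\rho=Vs-s',\qquad d\tau=(g-1)\rho-Es,\qquad \sN\tau=\p s+d\kappa,\qquad g\kappa=\kappa.
\end{equation}
The rest of the proof of Theorem \ref{thm:eq} is algebra.

\subsection{Freeness and the growth of bars}
\label{sec:free}
We use the following observation twice.

\begin{Lemma}
\label{lem:free}
Let $Y$ be a free module of rank at most $m$ over a non-zero commutative ring, with a differential whose cohomology is free of rank $m$. Then $Y$ has rank $m$ and the differential is zero.
\end{Lemma}

\begin{proof}
Lift a basis of the cohomology to cocycles. They are linearly independent. By McCoy's theorem, $Y$ has rank $m$ and the determinant of the matrix formed by these cocycles is not a zero divisor. This determinant annihilates the differential.
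\end{proof}

Assume that $b\leq p\beta(K)$. We claim that the Tate cohomology of $C^{\otimes p}$ is free of rank $2r$. Replace $C$ by $C_{\min}(K)\otimes R_b$ and decompose it as in Section \ref{sec:bars}. Tensor products of summands that are not all the same are permuted freely and can be discarded. A summand of rank one contributes a free module of rank two.

For a summand with $da=T^{\beta_i}a'$, regard $d$ as a perturbation of the zero differential. The unperturbed Tate complex retracts onto the four generators coming from $a^{\otimes p}$ and $(a')^{\otimes p}$, by a retraction preserving the number of factors $a'$. Each application of $d$ raises this number by one. Hence the perturbed differential is divisible by $T^{p\beta_i}$ and vanishes. This proves the claim. When $b\leq\beta(K)$, the complex $C_{\min}(K)\otimes R_b$ has a basis of cocycles $a_i$, and the Tate cohomology has the basis
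\begin{equation}
\label{eq:basis}
\big(a_i^{\otimes p},0\big),\quad \big(0,a_i^{\otimes p}\big),\qquad 1\leq i\leq r.
\end{equation}

Modulo $T^\eps$ and $u$, the differential of $X_G$ is that of the cone of $g-1$ on $\bar X$. By \eqref{eq:Xbar}, the cohomology of this cone has dimension at most $2r$, and it has a homogeneous basis $\xi_i$ with degrees as in (E3). Choose a deformation retraction of the cone onto its cohomology, over $\F$. The perturbation lemma turns it into a deformation retraction of $X_G$ onto a free complex $Y$ over $\CR_b[[u]]$ with basis $\xi_i$. The series involved converge because $T^\eps$ is nilpotent and $X_G$ is $u$-adically complete. The reductions of the resulting inclusion and projection do not involve $q$.

Thus $P(\,\cdot\,;1)$ gives a map $(C^{\otimes p})_G\to Y$ of finite free complexes. After $u$ is inverted, its reduction is a quasi-isomorphism by the localization theorem. The ring $R_b((z))$ is local with residue field $\F((z))$. By Nakayama's lemma, $P(\,\cdot\,;1)$ itself induces an isomorphism in Tate cohomology.

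By Lemma \ref{lem:free}, applied to $Y[u^{-1}]$, the complex $Y$ has rank $2r$ and zero differential. We set
$$
\CH=H(X_G)=Y.
$$

The cohomology of $X_G/uX_G$ is then free of rank $2r$ over $\CR_b$. By \eqref{eq:X}, this complex is homotopy equivalent to the cone of an endomorphism of $C_{\min}(K^{(p)})\otimes R_b$. That cone has rank $2r$, so its differential vanishes by Lemma \ref{lem:free}. Hence $\beta(K^{(p)})\geq b$. As $b\leq p\beta(K)$ was arbitrary, (E1) follows.

To prove (E2), represent $e$ by a local cocycle $a$. The class of $(a^{\otimes p},0)$ in local Tate cohomology is non-zero. By the localization theorem, the image of $a^{\otimes p}$ in $\bar X$ is a non-zero cocycle. It lies in the summand of $\bar X$ belonging to $x^p$ and has degree $-p\Delta(x)$. By (LF1), this summand vanishes in lower degrees. So the cocycle is not exact, and $e^p\neq0$ by \eqref{eq:Xbar}.

\subsection{The connection}
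Let now $b\leq\beta(K)$. Set $B=-\sum_{0\leq i<j<p}E_ig^j$, and define an operator on $X_G$ by
$$
\nabla(x,y)=\big(u\p x+Vx+uBy,\ \ Egx+u\p y+Vy\big).
$$
Given $[d,V]=0$, the four matrix entries of the equation $\nabla\sd=\sd\nabla$ are
\begin{align*}
B(g-1)&=\sN Eg-[\p,d], & [d,B]&=V\sN-\sN V,\\
[d,E]g&=gV-Vg, & (g-1)B&=E\sN-[\p,d].
\end{align*}
All four follow from \eqref{eq:VE} and the telescoping sums
$$
B(g-1)=\sum_iE_i(g^{i+1}-1),\qquad (g-1)B=E\sN-\sum_iE_i,
$$
$$
[d,B]=\sum_j(V_0-V_j)g^j.
$$
So $\nabla$ descends to $\CH$, and it clearly obeys the Leibniz rule. Its reduction is $u\p$. Since the reduced retraction does not involve $q$, every $\nabla\xi_i$ reduces to zero. This completes the proof of (E3).

In the notation of \eqref{eq:disk}, define
$$
\St_a^0[\xi]=[(s,0)],\qquad \St_a^1[\xi]=[(0,s)],
$$
and extend linearly over $\CR_b[[u]]$. These maps are well defined, because $\sN$ kills invariant cochains and an exact $\xi$ gives an $s$ with an invariant primitive.

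Put $\sL=\sum_{i=0}^{p-1}(i+1)g^i$. In characteristic $p$ we have $\sL(g-1)=-\sN$, and $Bs=\sL Es$ for invariant $s$. Substituting \eqref{eq:disk} into the formula for $\sd$, we find
\begin{align*}
\sd(\rho-u\kappa,\ \tau)&=(u\p s+Vs-s',\ Es)=\nabla(s,0)-(s',0),\\
\sd(-u\sL\tau,\ u\kappa-\rho)&=(uBs,\ u\p s+Vs-s')=\nabla(0,s)-(0,s').
\end{align*}
Together with the Leibniz rule, this shows that $\St_a^0$ and $\St_a^1$ intertwine $u\p+c_1*$ with $\nabla$. The elements $\St^0_{a_i}(1)$ and $\St^1_{a_i}(1)$ are the images of the basis \eqref{eq:basis}, so they span $\CH[u^{-1}]$. This proves (E4).

Finally, the map in (E5) is induced by $(x,y)\mapsto x|_{u=0}$, followed by \eqref{eq:X}. The proof of Theorem \ref{thm:eq} is complete. \qed

\section{Symplectically degenerate maxima}
\label{sec:sdm}

It remains to prove Proposition \ref{prop:sdm}. That a symplectically degenerate maximum forces infinitely many periodic orbits is known, in increasing generality, from \cite{Hi,Gi,GG09,He,BSWX}. Our hypothesis concerns only the iterations $p^j$, so we give a direct argument. As in \cite{Gi}, we bound the Hamiltonian from above by a radial function. We then use the non-nilpotence of the local product, a characteristic feature of such orbits \cite{GG10,Ci}.

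\subsection{A radial upper bound}
Suppose that $\Delta(x)\in2\Z$ and that $\HF(K,x)$ is non-zero in degree $-\Delta(x)$. Choose a one-periodic family of Darboux charts $\psi_t$, centered at $x(t)$, in which the mean index is zero. In these charts the flow is generated by a germ $\tilde K$ whose local Floer homology is non-zero in Conley--Zehnder index $n$.

We use the geometric description of such germs from \cite{Gi,GG10}; see also \cite[Section 5.2]{GG09}. After changing the charts by a local Hamiltonian loop of zero Maslov index and a linear symplectic map, the origin is a strict local maximum of $\tilde K_t$ for all $t$, with Hessian as small as we wish. Thus we may assume that $\tilde K_t(0)=0$ and
$$
-\delta|\zeta|^2\leq\tilde K_t(\zeta)<0
$$
for small $\zeta\neq0$, where $\delta>0$ is small.

Choose a smooth function $h=h(|\zeta|^2)$ with $h(0)=0$ such that $h>\tilde K_t$ and $-\delta<h'<0$ away from the origin. Along the linear homotopy from $h$ to $-\delta|\zeta|^2$, the origin is a uniformly isolated orbit. Hence the local continuation map of this monotone homotopy is an isomorphism of one-dimensional spaces. It factors through the local Floer homology of $\tilde K$.

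Passing to the charts changes all Hamiltonians by the same additive term. So there is a Hamiltonian $K^+\geq K$ on $M$ that is given by $h$ in the charts near $x$ and whose other orbits are non-degenerate. By the previous paragraph, the image of the monotone map
$$
\HF(K^+,x)\to\HF(K,x)
$$
contains a class $e\neq0$ of degree $-\Delta(x)$. Applying (E2) repeatedly, we get
\begin{equation}
\label{eq:e}
e^k\neq0\quad\text{for every power $k$ of $p$}.
\end{equation}
The grading is no longer needed, and we set $q=1$.

\subsection{Proof of Proposition \ref{prop:sdm}}
Fix $0<b<\min\{\beta(K),\beta(K^+)\}$. Let $\chi$ be a radial cut-off function, with $0\leq\chi\leq1$ and $\chi=1$ near the origin. We view it as a function on $M$ via $\psi_0$. The action selector and the lengths of the finite bars of $\lambda\chi$ are bounded by a universal multiple of the displacement energy of the support \cite{Us10,Us11}. Take the support so small that all these numbers are less than $b/4$ for every $\lambda\geq0$.

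For $a>0$, put $K^a=K^+-a\chi\circ\psi_t^{-1}$. Fix $a$ so small that $K^a$ and $K^+$ have the same orbits and $\beta(K^a)>b$. This is possible because $h'\neq0$ on the support of $d\chi$, and $\beta$ is continuous when $r$ is fixed.

Consider the continuation maps
$$
\HF(K^a;b)\xrightarrow{\;\Psi\;}\HF(K^+;b)\longrightarrow\HF(K;b).
$$
By the convention of Section \ref{sec:floer}, $\Psi$ includes the factor $T^a$. Since $K^+-K^a=a$ near $x$, the reduction of $\Psi$ is the identity on the local Floer homology of $x$. Since $b<\beta(K^a)$, every local class lifts to $\HF(K^a;b)$. So there is $\alpha\in\HF(K^a;b)$ whose image $\alpha'\in\HF(K;b)$ reduces to $e$.

Let $k$ be a power of $p$ with $ka>b$. By (E1), $\HF(K^{(k)};b)$ is free over $R_b$. By \eqref{eq:e}, the class $(\alpha')^k$ has non-zero reduction. Therefore
\begin{equation}
\label{eq:nonzero}
T^{\lambda}(\alpha')^k\neq0\quad\text{for all }\lambda<b.
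\end{equation}

On the other hand, continuation maps commute with products. Hence $(\alpha')^k$ is the image of $\Psi_k(\alpha^k)$, where $\Psi_k$ is the continuation map from $(K^a)^{(k)}$ to $(K^+)^{(k)}$, including the factor $T^{ka}$. (Hamiltonians with non-isolated orbits are replaced here by non-degenerate perturbations, at the cost of an arbitrarily small power of $T$.) Radial flows commute, and so
$$
(K^+)^{(k)}=(K^a)^{(k)}\#(ka\chi),
$$
where $\#$ denotes the Hamiltonian generating the composition of the flows. Consequently, $\Psi_k$ is multiplication by the PSS class $\sigma\in H(C(ka\chi))$ representing $T^{ka}\cdot1$.

By the choice of $\chi$, there is a class $\sigma'\in H(C(ka\chi))$ representing $T^{b/4}\cdot 1$. The difference $\sigma-T^{ka-b/4}\sigma'$ is a torsion class, and so it is killed by $T^{b/4}$. Thus $T^{b/4}\sigma=T^{ka}\sigma'$, which vanishes modulo $T^b$. Allowing for the perturbations, we conclude that $T^{b/2}(\alpha')^k=0$. This contradicts \eqref{eq:nonzero}. \qed

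\end{document}
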